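# Generally convergent root finders exist in two variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** McMullen proved that no rational iteration in one complex variable is a generally convergent root finder for polynomials of degree at least 4. The Weierstrass and Ehrlich–Aberth methods, which use several variables, are also not generally convergent. Reinke, Schleicher and Stoll asked whether McMullen's theorem extends to several variables. We show that it fails already in two: one explicit rational iteration of $\mathbb C^2$ finds a root of every polynomial from an open set of starting points of full measure. We also construct two generally convergent methods with superattracting solutions. One iterates on $\mathbb C^d$ and finds all $d$ roots simultaneously. The other uses five variables, whatever the degree.

## 1. Introduction

A *root finder in $k$ variables* for degree $d$ is a family of maps $T_p:\mathbb C^k\dashrightarrow\mathbb C^k$ that is rational in the variables and in the coefficients of the monic degree $d$ polynomial $p$. It is *generally convergent* if, for an open dense set of $p$, an open dense set of starting points has orbits whose first coordinate converges to a root. A *simultaneous* method has $k=d$, and its orbits should converge to a *root vector*, that is, an ordering of all the roots. Convergence always includes that $T_p$ is holomorphic at every point of the orbit.

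### Previous results

Smale [Sm] asked whether generally convergent root finders exist. For $k=1$, McMullen [Mc1] proved that they exist exactly when $d\le3$. Doyle and McMullen [DM] showed that towers of one-variable algorithms solve the quintic but not the sextic. The obstruction disappears if one allows complex conjugation (Shub–Smale [SS]), specially chosen starting points (Hubbard–Schleicher–Sutherland [HSS]), or random step sizes (Sumi [Su]).

In several variables, the two standard methods fail. The Weierstrass method is not generally convergent for $d\ge3$ (Reinke–Schleicher–Stoll [RSS]), and neither is the Ehrlich–Aberth method for $d\ge7$ (Grabbel–Srkalovic–Schleicher [GSS]). After recalling McMullen's theorem, [RSS, §2] says: "It is natural to ask whether a similar result holds also for root finding methods in several variables."

The known positive results in arbitrary degree iterate on an auxiliary space whose dimension grows with $d$, and read off roots from it. They include:

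- the power and quotient-difference methods, which converge linearly when the moduli of the roots are distinct;
- Sebastião e Silva's repeated squaring in $\mathbb C[Z]/(p)$, developed in [Ho, Ca];
- the symmetric maps of $\mathbb P^{d-2}$ of Crass and Ueno [Cr2, U].

Crass also found two-dimensional methods for particular Galois groups [Cr1]. To my knowledge, no generally convergent method was known whose number of variables is independent of $d$. Nor was a generally convergent simultaneous method known whose root vectors are attracting fixed points.

### New results

**Theorem A (two variables).** *For every nonconstant polynomial $p$, consider*
$$F_p(z,s)=\Big(z-4s^2(1+is)\frac{p(z)}{p'(z)},\ \frac{s}{1+s^2}\Big).$$
*There is an open set of full measure in $\mathbb C^2$ on which every orbit converges to a point $(\alpha,0)$ with $p(\alpha)=0$.*

Sets of full measure are dense. Together with McMullen's theorem, this shows that **for every $d\ge4$, the least number of variables of a generally convergent root finder is exactly two.**

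Convergence in Theorem A is slow. The next two theorems show that general convergence is compatible with fast local convergence. Call $x^*$ a *fixed point of order $m$* if $T_p$ is holomorphic at $x^*$ and $T_p(x)-x^*=O(|x-x^*|^m)$. For $m\ge2$, its basin is open.

**Theorem B (all roots at once).** *For all $d,m\ge2$ there is a simultaneous method $T_p:\mathbb C^d\dashrightarrow\mathbb C^d$ such that, for every $p$ with simple roots, all $d!$ root vectors are fixed points of order $m$ and the union of their basins has full measure. The method commutes with affine changes of the variable of $p$.*

**Theorem C (bounded dimension and fast convergence).** *For all $d\ge2$ and $m\ge64d$ there is a root finder in five variables such that, for every $p$ with simple roots, the points $(\alpha,0,0,0,0)$ with $p(\alpha)=0$ are fixed points of order $m$ and the union of their basins has full measure.*

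These are existence theorems, and no claim of practical efficiency is made.

We use repeatedly that a dominant rational map pulls null sets back to null sets. In particular, almost every orbit avoids any given proper algebraic subset.

## 2. Proof of Theorem A

The map follows the Newton flow $\dot z=-p/p'$ (see [Sm], and [FS] for small constant steps). Its steps have size about $2/n$, as in stochastic approximation. The difficulty is that poles of $p/p'$ can throw an orbit anywhere, at arbitrarily late times. We handle this by controlling all critical orbits. The factor $1+is$ bends the flow enough to break every connection between critical points of $p$.

### 2.1 The step sizes

Assume $\operatorname{Re}s_0\neq0$ and put $t_n=1/s_n$. Then $t_{n+1}=t_n+1/t_n$, so
$$\operatorname{Re}t_{n+1}=(1+|t_n|^{-2})\operatorname{Re}t_n.$$
A bounded subsequence of $(t_n)$ would force $|\operatorname{Re}t_n|\to\infty$, which is absurd. Hence $t_n\to\infty$. From $t_{n+1}^2=t_n^2+2+t_n^{-2}$ we get $t_n^2=2n+O(\log n)$. Therefore
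$$h_n:=4s_n^2(1+is_n)=\frac2n\pm\frac{i\sqrt2}{n^{3/2}}+O\Big(\frac{\log n}{n^2}\Big),\tag{1}$$
with a sign independent of $n$. The estimate is locally uniform in $s_0$, because once $\operatorname{Re}(t_n^2)>1$, this quantity grows by at least 1 per step.

Fix $s_0$. Write $V=p/p'$ and $f_n(z)=z-h_nV(z)$, so that $z_{n+1}=f_n(z_n)$. Let $\mathcal C$ be the set of critical points of $p$ that are not roots. Let $k_c\ge2$ be the local degree of $p$ at $c\in\mathcal C$, and put
$$\rho(z)=\min\Big(1,\ \min_{c\in\mathcal C}|z-c|^{k_c}\Big).$$

**Lemma 1.** *There is $M_0$ such that, for large $n$ and $\rho(z)\ge M_0/n$,*
$$p(f_n(z))=p(z)e^{-h_n+E},\qquad |E|\le\frac{M_0}{2n^2\rho(z)}.$$
*In particular, $\operatorname{Re}(-h_n+E)\le-1/n$.*

*Proof.* Taylor's formula gives
$$p(z-hV(z))=p(z)\Big(1-h+\sum_{j\ge2}\frac{(-h)^j}{j!}A_j(z)\Big),\qquad A_j=\frac{p^{(j)}p^{j-1}}{(p')^j}.$$
The function $A_j$ is regular at infinity and at the roots, including multiple ones. At $c\in\mathcal C$ it has a pole of order at most $k_c(j-1)$. Hence $A_j=O(\rho^{1-j})$, and the sum is $O(|h|^2/\rho)$ when $|h|\le\rho$. Take logarithms and choose $M_0$ large. ∎

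Consequently:

$(*)$ *An orbit with $\rho(z_n)\ge M_0/n$ for all large $n$ converges to a root.*

Indeed, $p(z_n)\to0$, and then $z_{n+1}-z_n\to0$. Along a convergent orbit $\rho$ is bounded below. So, unless the orbit lands exactly on a root,
$$|p(z_n)|\asymp n^{-2}.\tag{2}$$

For small $\varepsilon$ and large $n$, Lemma 1 also shows that $\{|p|<\varepsilon\}$ is forward invariant and that orbits in it converge. This is locally uniform in $s_0$. The set of convergent starting points with $\operatorname{Re}s_0\ne0$ is therefore open.

By Fubini, it remains to show that almost every $z_0$ converges for our fixed $s_0$. If $\mathcal C=\emptyset$, this follows from $(*)$. Assume from now on that $\mathcal C\ne\emptyset$. Then every $f_n$ is nonconstant.

### 2.2 Leaving a critical point

Fix $c\in\mathcal C$ and let $\Sigma=\{\sigma:p(c)e^\sigma\in p(\mathcal C)\}$. This set contains $0$ and is a finite union of cosets of $2\pi i\mathbb Z$. The local expansions of $p$ at the points of $\mathcal C$ give $b>0$ such that
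$$p(z)=p(c)e^\lambda\quad\Longrightarrow\quad\rho(z)\ge b\min(1,\operatorname{dist}(\lambda,\Sigma)).\tag{3}$$

**Lemma 2.** *Let $M\ge M_0$ and $M'>0$, and let $n$ be sufficiently large. Suppose that $p(z_n)=p(c)e^{\lambda_n}$ with $\operatorname{Re}\lambda_n\le-M/(bn)$ and $|\lambda_n|\le M'/n$. Then $\rho(z_j)\ge M/j$ for all $j\ge n$.*

*Proof.* Assume inductively that $\rho(z_l)\ge M/l$ for $n\le l<j$. Lemma 1 defines $\lambda_{l+1}=\lambda_l-h_l+E_l$ with $p(z_l)=p(c)e^{\lambda_l}$. The real part of $\lambda_l$ drops by at least $1/l$ at step $l$. All constants below are independent of $n$ and $j$.

The set $\operatorname{Re}\Sigma$ is finite. So there is $A$ such that $\operatorname{dist}(\lambda_l,\Sigma)\ge1$ for $l\ge An$. These indices contribute $O(1/n)$ to $\sum|E_l|$.

For $l<An$, the numbers $\operatorname{Re}\lambda_l$ are $1/(An)$-separated, and
$$\rho(z_l)\ge\max\Big(\frac{M}{An},\ b\min\big(1,\operatorname{dist}(\operatorname{Re}\lambda_l,\operatorname{Re}\Sigma)\big)\Big).$$
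Comparison with the harmonic series gives $\sum1/\rho(z_l)=O(n\log n)$ over these indices. Together with (1), this yields
$$\lambda_j=-\sum_{l=n}^{j-1}\Big(\frac2l\pm\frac{i\sqrt2}{l^{3/2}}\Big)+O\Big(\frac{\log n}n\Big).\tag{4}$$

Choose $\eta>0$ so that nonzero elements of $\Sigma$ have modulus at least $4\eta$, and nonreal elements have $|\operatorname{Im}\sigma|\ge4\eta$. By (4), $|\operatorname{Im}\lambda_j|<\eta$ for large $n$. There are two cases.

- If $\operatorname{Re}\lambda_j\ge-\eta$, the nearest point of $\Sigma$ is $0$. Its distance from $\lambda_j$ is at least $M/(bn)$.
- If $\operatorname{Re}\lambda_j<-\eta$, then (4) forces $j\ge(1+\eta/4)n$. By (4) again, $|\operatorname{Im}\lambda_j|$ is at least a positive constant times $n^{-1/2}$. Hence so is $\operatorname{dist}(\lambda_j,\Sigma)$.

In both cases (3) gives $\rho(z_j)\ge M/n\ge M/j$. ∎

### 2.3 The model at a critical point

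Write $k=k_c$ and $V(z)\sim\gamma(z-c)^{1-k}$ near $c$. Fix a $k$-th root of $2\gamma$ and put $\varphi_n(u)=c+(2\gamma)^{1/k}n^{-1/k}u$. Locally uniformly on $\mathbb C\setminus\{0\}$,
$$\varphi_{n+1}^{-1}\circ f_n\circ\varphi_n(u)\to R(u):=u-u^{1-k},\qquad n\log\frac{p(\varphi_n(u))}{p(c)}\to\frac{2u^k}k.\tag{5}$$
Also $n\rho(\varphi_n(u))=2|\gamma||u|^k$ for bounded $u$ and large $n$.

Let $\mathcal B$ be the set of points whose $R$-orbit tends to $\infty$ without landing on it. Near infinity,
$$R(u)^k=u^k-k+O(u^{-k}).$$
Hence $\mathcal B$ is open, and $\operatorname{Re}\big(R^j(u)^k\big)\to-\infty$ locally uniformly on $\mathcal B$.

**Lemma 3.** *$\mathcal B$ has full measure.*

*Proof.* The critical points of $R$ are the $k$ solutions of $u^k=1-k$ and, if $k>2$, the pole $0$. On the rays $u^k<0$, the map multiplies $u$ by $1+|u|^{-k}$. So those $k$ critical points lie in $\mathcal B$. The closed postcritical set is therefore countable and meets the Julia set only at $\infty$.

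By Sullivan's theorem and the classification of Fatou components [Mi], every Fatou orbit tends to $\infty$. When the Julia set of a rational map is not the whole sphere, the orbit of almost every Julia point approaches the closed postcritical set [Mc2, Theorem 3.9]. Here such an orbit also tends to $\infty$. Only countably many points land on $\infty$. ∎

**Lemma 4.** *Let $L\subset\mathcal B$ be compact and let $M\ge M_0$. There are $J$ and a compact set $L'\subset\mathcal B$ with the following property. If $n$ is large and $z_n\in\varphi_n(L)$, then $z_j\in\varphi_j(L')$ for $n\le j\le n+J$, and $\rho(z_j)\ge M/j$ for $j\ge n+J$. In particular, the orbit converges to a root.*

*Proof.* Choose $J$ so that $\operatorname{Re}\big(2R^J(u)^k/k\big)<-M/b-1$ on $L$. Let $L'\subset\mathcal B$ be a compact neighbourhood of $\bigcup_{0\le j\le J}R^j(L)$. Apply (5) for $J$ steps, and then Lemma 2. ∎

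### 2.4 The exceptional set is null

We now index $\varphi_n$ and $\mathcal B$ by $c$. Choose $Q$, and then $M\ge M_0$, so that for large $n$
$$\{\rho<M_0/n\}\subset\bigcup_c\varphi_{c,n}(\{|u|\le Q-1\}),\qquad\bigcup_c\varphi_{c,n}(\{|u|\le Q\})\subset\{\rho<M/n\}.$$

For large $n$, the map $f_n$ fixes $\infty$ and has degree $1+\sum(k_c-1)$. It thus has $\sum(2k_c-2)$ critical points. The poles account for $\sum(k_c-2)$ of them. By (5) and Hurwitz's theorem, for each $c$ there are $k_c$ more, whose $\varphi_{c,n}$-coordinates tend to the solutions of $u^{k_c}=1-k_c$. This accounts for all of them.

Apply Lemma 4 to compact neighbourhoods of these solutions. We obtain $n_1$ and compact sets $L'_c\subset\mathcal B_c$ such that, for $g_n=f_{n-1}\circ\dots\circ f_{n_1}$:

$(**)$ *Every critical value of $g_n$ in $\varphi_{c,n}(\{|u|\le Q\})$ lies in $\varphi_{c,n}(L'_c)$.*

Let $X_n$ be the set of points whose orbit from time $n$ stays finite and does not converge to a root. Suppose that $z\in X_{n_1}$ is a Lebesgue density point of $X_{n_1}$. By $(*)$, for some $c$ and along a subsequence,
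$$u_n:=\varphi_{c,n}^{-1}(g_n(z))\to u_*,\qquad|u_*|\le Q-1.$$
Lemma 4 shows that $u_*\notin\mathcal B_c$. So $u_*$ has positive distance from $L'_c$.

By $(**)$, there is $r>0$ such that the discs $\varphi_{c,n}(D(u_n,2r))$ contain no critical value of $g_n$, for large $n$ in the subsequence. On each of them, $g_n$ has a univalent inverse branch sending the centre to $z$. This branch omits $\infty$ and the roots, because $g_n$ fixes them.

By Lemmas 3 and 4, the proportion of $\varphi_{c,n}(D(u_n,r))$ occupied by $X_n$ tends to zero. Koebe's distortion theorem then gives discs $D(z,r_n)$ in which the proportion of $X_{n_1}$ tends to zero. These discs contain no root, so their radii are bounded. This is impossible at a density point.

Thus $X_{n_1}$ is null, and so is $X_0$. Only countably many starting points ever reach $\infty$. Theorem A follows. ∎

## 3. Proof of Theorem B

The power map $[u_j]\mapsto[u_j^m]$ of $\mathbb P^{d-1}$ underlies repeated squaring [Ho, Ca]. If $|u_1|>\dots>|u_d|$, it drives all the ratios $u_{i+1}/u_i$ to zero. Each of the $d!$ orderings thus gives a superattracting fixed point on the permutohedral blow-up of $\mathbb P^{d-1}$. The new step is a birational chart, symmetric in the roots, that identifies these fixed points with the root vectors.

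### 3.1 The chart

Treat the roots $\alpha_1,\dots,\alpha_d$ and the approximations $v_1,\dots,v_{d-1}$ as variables. Put
$$\nu=d(d-1),\qquad D=\prod_{i\ne j}(\alpha_i-\alpha_j),\qquad L_j(Z)=\prod_{i\ne j}\frac{Z-\alpha_i}{\alpha_j-\alpha_i},$$
and write $[k]=\{1,\dots,k\}$. For $k=1,\dots,d-1$ in turn, for $j\in[d]$, and for $I\subset[d]$ with $|I|=k$, define
$$\phi_{kj}=\prod_{i<k}(\alpha_j-v_i)\prod_{J\ni j,\ |J|<k}\chi_J,\qquad c_{kj}=(\alpha_j-v_k)\phi_{kj},$$
$$\Delta_I=\det(c_{ij})_{i\le k,\ j\in I},\qquad\Lambda_I=\frac{\Delta_I^\nu}{D^{k(k+1)/2}\prod_{\emptyset\ne J\subsetneq I}\Lambda_J},$$
$$e_I=\prod_{i\le k}\sum_{j\in I}L_j(v_i),\qquad\chi_I=\frac{\Lambda_I}{\Lambda_I+e_I}.$$

Let $\pi_\alpha(v)=[u_1:\dots:u_d]$ be the kernel of the $(d-1)\times d$ matrix $(c_{kj})$. Among the $v_i$, the function $\phi_{kj}$ involves only $v_1,\dots,v_{k-1}$. Since $\nu$ is even, renumbering the roots only permutes the columns, and hence the $u_j$.

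Fix $\alpha^*$ with distinct entries, and put $v^*=(\alpha_1^*,\dots,\alpha_{d-1}^*)$. Let $\mathcal O$ be the local ring of rational functions regular at the *base point* $(\alpha^*,v^*)$. Write $f\doteq g$ if $f/g$ is a unit of $\mathcal O$.

**Lemma 5.** *The recursion is well defined. There are $\ell_1,\dots,\ell_{d-1}\in\mathcal O$ such that the following hold for each $k$.*

1. *$\phi_{kj}$ is a unit for $j\ge k$, and lies in $(\ell_j\cdots\ell_{k-1})^2\mathcal O$ for $j<k$.*
2. *Subtracting $\mathcal O$-multiples of earlier rows turns row $k$ into a row $(\tilde c_{kj})_j$ with $\tilde c_{kj}=0$ for $j<k$ and $\tilde c_{kk}=\ell_k$. At the base point, $\tilde c_{kj}=q_k(\alpha_j^*)$, where $q_k(Z)=\prod_{i\le k}(Z-\alpha_i^*)$.*
3. *The ideals $(\ell_1,\dots,\ell_k)$ and $(\alpha_1-v_1,\dots,\alpha_k-v_k)$ are equal.*
4. *$\Lambda_{[k]}\doteq\chi_{[k]}\doteq\ell_k^\nu$. For every other $I$ of size $k$, the functions $\Lambda_I$ and $\chi_I$ are units, and $\chi_I=1$ at the base point.*

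*Proof.* We use induction on $k$. Statement 4 for smaller sets gives statement 1. It also shows that $c_{kj}$ has the value $q_k(\alpha_j^*)$ at the base point.

Set $\tilde c_{kj}=c_{kj}-\sum_{l<k}\mu_l\tilde c_{lj}$, where successively
$$\mu_l=\Big(c_{kl}-\sum_{r<l}\mu_r\tilde c_{rl}\Big)\Big/\ell_l.$$
Then $\tilde c_{kj}=0$ for $j<k$. By statement 1 and induction on $l$,
$$\mu_l\in\ell_l(\ell_{l+1}\cdots\ell_{k-1})^2\mathcal O.$$
So the $\mu_l$ are regular and vanish at the base point. This proves statement 2, with $\ell_k:=\tilde c_{kk}$. Modulo $(\ell_1,\dots,\ell_{k-1})$ we have $\ell_k\equiv(\alpha_k-v_k)\phi_{kk}$, which proves statement 3.

Let $|I|=k$, and let $r\ge0$ be maximal with $[r]\subset I$. The triangular form gives
$$\Delta_I=\ell_1\cdots\ell_r\det(\tilde c_{ij})_{r<i\le k,\ j\in I\setminus[r]}.$$
For $i>r$, the polynomial $q_i$ is $q_{r+1}$ times a monic polynomial of degree $i-r-1$. At the base point, the last determinant is therefore a Vandermonde determinant times $\prod_{j\in I\setminus[r]}q_{r+1}(\alpha_j^*)$. It is nonzero because $r+1\notin I$.

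Hence $\Delta_I\doteq\ell_1\cdots\ell_r$, and the claims about $\Lambda_I$ follow from its definition. Finally, at the base point $e_I$ equals $1$ if $I=[k]$ and $0$ otherwise. This gives the claims about $\chi_I$. ∎

**Lemma 6.** *The ratios $t_i=u_{i+1}/u_i$ are regular and vanish at the base point, and $(\alpha,t_1,\dots,t_{d-1})$ are local coordinates there. The map $\pi_\alpha:\mathbb C^{d-1}\dashrightarrow\mathbb P^{d-1}$ is birational, both for variable $\alpha$ and for $\alpha=\alpha^*$.*

*Proof.* By the triangular form, the kernel is one-dimensional. Its equations are
$$\ell_iu_i+\sum_{j>i}\tilde c_{ij}u_j=0,$$
and $\tilde c_{i,i+1}$ is a unit. Descending induction on $i$ gives
$$t_i=\frac{-\ell_i}{\tilde c_{i,i+1}+\sum_{j>i+1}\tilde c_{ij}\,t_{i+1}\cdots t_{j-1}}\doteq\ell_i.$$
The first assertion now follows from Lemma 5(3).

The original $k$-th equation reads
$$v_k\sum_j\phi_{kj}\frac{u_j}{u_k}=\sum_j\alpha_j\phi_{kj}\frac{u_j}{u_k}.$$
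In the sum on the left, the term $j=k$ is a unit, and the terms $j>k$ vanish at the base point. The terms $j<k$ also vanish there, by Lemma 5(1) and $u_j/u_k\doteq(\ell_j\cdots\ell_{k-1})^{-1}$. So that sum is a unit.

Thus $v_k$ is a rational function of $\alpha$, $t$ and $v_1,\dots,v_{k-1}$. By induction, $v$ is a rational function of $\alpha$ and $t$. Units remain nonzero when we set $\alpha=\alpha^*$, so the same argument applies to $\pi_{\alpha^*}$. ∎

### 3.2 The method

Define $T_p(v_1,\dots,v_d)=(v'_1,\dots,v'_d)$ by
$$[u]=\pi_\alpha(v_1,\dots,v_{d-1}),\qquad(v'_1,\dots,v'_{d-1})=\pi_\alpha^{-1}[u_1^m:\dots:u_d^m],\qquad\sum_{k=1}^dv'_k=\sum_{j=1}^d\alpha_j.$$
Like the Weierstrass map, it takes values in the hyperplane given by the last equation.

The power map commutes with permutations. So $T_p$ is symmetric in $\alpha$, and is therefore a rational function of $v$ and the coefficients of $p$. Evaluating it requires no knowledge of the roots.

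In the coordinates of Lemma 6, the map is $t_i\mapsto t_i^m$. Since $\alpha^*$ was any ordering of any $d$ distinct numbers, every root vector of every $p$ with simple roots is a fixed point of order $m$.

Fix such a $p$. For almost every starting point, the numbers $|u_j|$ are nonzero and distinct, and all the points $[u_j^{m^n}]$ lie in a Zariski open set on which $\pi_\alpha^{-1}$ is an isomorphism onto its image. Number the roots so that $|u_1|>\dots>|u_d|$. Then $t_i^{m^n}\to0$ for all $i$. By Lemma 6, the orbit converges to $(\alpha_1,\dots,\alpha_d)$.

Finally, apply $Z\mapsto aZ+b$ to all the $\alpha_j$ and $v_i$. Inductively, row $k$ is multiplied by $a^k$, while $\Lambda_I$, $e_I$ and $\chi_I$ are unchanged. So $[u]$ is unchanged, and $T$ is affinely equivariant. ∎

## 4. Proof of Theorem C

We use the orbit $z_n$ of Theorem A as a sequence of guesses. A further variable $y$ runs a fast local method when it is near a root, and is reset to the current guess otherwise. Multiplying the auxiliary variables by $p(y)$ then makes each solution a regular fixed point.

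### 4.1 Construction

Let $\delta=d+5$ and $K=\delta+1$. For $\xi=(\xi_0,\xi_1,\xi_2)$, put $z=\xi_1/\xi_0$ and $s=\xi_2/\xi_0$. Then
$$H(\xi)=\xi_0^\delta\,p'(z)(1+s^2)\cdot\big(1,F_p(z,s)\big)$$
is a homogeneous polynomial map of $\mathbb C^3$ of degree $\delta$ that lifts $F_p$.

Let $\tau$ be the Chebyshev polynomial with $\tau(\zeta+\zeta^{-1})=\zeta^K+\zeta^{-K}$. Let $N$ be the polynomial of degree less than $dm$ with $N(y)\equiv\beta\pmod{(y-\beta)^m}$ at every root $\beta$. Its coefficients are rational in those of $p$, and regular when the roots are simple. Put
$$P=p(y),\qquad B=\xi_2^{14}\theta,\qquad\chi=\frac{BP^{15}}{1+BP^{15}},\qquad\omega=\chi s^{-14}P^m,\qquad Y=\frac{N(y)+\omega z}{1+\omega}.$$
The root finder is the map
$$(y,\xi,\theta)\mapsto(Y,H(\xi),\tau(\theta)),$$
written in the coordinates $(y,w_0,w_1,w_2,w_3)=(y,P\xi_0,P\xi_1,P\xi_2,P\theta)$.

In these coordinates,
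$$\omega=P^m\frac{w_0^{14}w_3}{1+w_2^{14}w_3},\qquad\omega z=P^m\frac{w_0^{13}w_1w_3}{1+w_2^{14}w_3}.$$
So near $(\beta,0,0,0,0)$, the functions $Y-\beta$ and $p(Y)$ are holomorphic and divisible by $P^m$. The other components of the map are
$$p(Y)P^{-\delta}H(w_0,w_1,w_2)\qquad\text{and}\qquad p(Y)\,\tau(w_3/P).$$
Since $m\ge K>\delta$, these are holomorphic there and vanish to order at least $m$. This proves the local assertion.

As a function of $y$, the map $Y$ fixes all the roots and so is nonconstant. The whole map is therefore dominant. We may discard all orbits on which $P$, $p(z)$, $\xi_0$ or one of the denominators above ever vanishes.

By Theorem A and (2), for almost every initial $\xi$ there is a root $\alpha$ with
$$|z_n-\alpha|\asymp n^{-2},\qquad|s_n|^{-14}\asymp n^7.$$
Fix such a $\xi$. Each step multiplies $\log|\xi_0|$ by $\delta$ and adds $O(1)$. Write the initial $\theta\notin[-2,2]$ as $\zeta+\zeta^{-1}$ with $G=\log|\zeta|>0$. Then
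$$\log|B_n|=GK^n+O(\delta^n).\tag{6}$$

Call an orbit *absorbed* if it converges to one of our fixed points. This happens whenever $K^{-n}\log|P_n|\to-\infty$, because then $P$ and all the $w_j$ tend to zero. By Fubini, it suffices to prove absorption for almost every $G$ and almost every $y_0$.

Below, $n$ is large. Constants and thresholds may depend on $p$, $m$, $\xi$ and $\theta$, but not on $y_0$.

### 4.2 Orbits near a root

Near a root $\beta$ we have $N-\beta=O(|P|^m)$. If moreover $|\chi|\ge1/2$, then $|P|^m=O(n^{-7}|\omega|)$. Since $|z_n-\beta|$ is at least a constant times $n^{-2}$, this gives
$$Y-\beta=\frac{(N-\beta)+\omega(z_n-\beta)}{1+\omega}=\frac{\omega(z_n-\beta)}{1+\omega}\big(1+O(n^{-5})\big).\tag{7}$$

Say that the orbit is *thrown* at time $n$ if $y_n$ lies in
$$\Theta_n=\{y:\ |P|\le1/n,\ |\chi|>1/|P|\}.$$
On this set $|1+1/(B_nP^{15})|<|P|$, so $|B_nP^{15}|\asymp1$. We measure derivatives and areas in the metric $|dP/P|$. On $\Theta_n$, the value of $\log P$ is within $O(|B_n|^{-1/15})$ of one of 15 points modulo $2\pi i$. Hence
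$$\operatorname{area}(\Theta_n)=O(|B_n|^{-2/15}).\tag{8}$$

**Lemma 7.**

(a) *If $|P_n|\le1/n$ and the orbit is not thrown at time $n$, then $y_{n+1}$ is near the same root as $y_n$, and $|P_{n+1}|\le|P_n|^{m-9}$. If the orbit is never thrown afterwards, it is absorbed.*

(b) *If $|B_nP_n^{15}|\le n^2$ and the orbit is not thrown at time $n$, then it is absorbed.*

*Proof.* (a) Both $\omega$ and $Y-\beta$ are $O(n^7|P_n|^{m-1})=O(n^{-1}|P_n|^{m-9})$. This gives the inequality. Iterating it gives absorption, since $m-9>K$.

(b) By (6), part (a) applies, and
$$|B_{n+1}P_{n+1}^{15}|\le|B_{n+1}|\,(n^2/|B_n|)^{m-9}\le\tfrac12.$$
Thus $|\chi|\le1$ at time $n+1$, so the hypothesis of (b) holds again. By induction the orbit is never thrown, and (a) gives absorption. ∎

### 4.3 Resets lead to absorption

Say that the orbit is *reset* at time $n$ if $|\omega|\ge n^4(1+|P|^m)$. We have
$$Y-z=\frac{N-z}{1+\omega}\qquad\text{and}\qquad N=O(1+|P|^m).$$
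So a reset gives $y_{n+1}=z_n+O(n^{-4})$.

**Lemma 8.** *For almost every $G$, every orbit that is reset at a sufficiently large time is absorbed.*

*Proof.* Suppose that an orbit is reset at time $n$ and is not absorbed. Then $y_{n+1}$ is near $\alpha$, and $P_{n+1}=p(z_n)(1+O(n^{-2}))$. By Lemma 7(a), there is a first time $k>n$ at which the orbit is thrown.

For $n<j<k$, Lemma 7 shows that $y_j$ is near $\alpha$, that $|P_j|\le1/j$, and that $|B_jP_j^{15}|>j^2$. At these times $\chi=1+O(j^{-2})$ and $\omega=O(j^{-2})$. By (7),
$$\log|P_{j+1}|=m\log|P_j|+\gamma_j+O(j^{-2}),$$
where
$$\gamma_j=\log|p'(\alpha)(z_j-\alpha)s_j^{-14}|=5\log j+O(1).$$
Solving the recursion gives
$$-\log|P_k|=m^{k-n-1}\big(a_{n,k}+O(n^{-2})\big),\qquad a_{n,k}=-\log|p(z_n)|-\sum_{j=n+1}^{k-1}m^{n-j}\gamma_j.$$
For large $n$ and all $k>n$, we have $\log n\le a_{n,k}\le3\log n$.

At time $k$ we have $|B_kP_k^{15}|\asymp1$. So (6) yields
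$$\log G=\log g_{n,k}+O(n^{-2}),\qquad g_{n,k}=15K^{-k}m^{k-n-1}a_{n,k}.\tag{9}$$

The numbers $g_{n,k}$ depend on neither $\theta$ nor $y_0$. They satisfy $g_{n,k+1}\ge2g_{n,k}$, because $m\ge6K$. Hence, for fixed $n$, the points of a bounded interval that lie within $n^{-3/2}$ of some $\log g_{n,k}$ form a set of measure $O(n^{-3/2})$. By Borel–Cantelli, almost every value of $\log G$ lies in only finitely many of these sets. For such $G$, relation (9) is impossible when $n$ is large. ∎

### 4.4 The remaining orbits form a null set

Fix $\theta$ with $G$ as in Lemma 8. Consider an orbit that is not absorbed, at a time $n\ge n_1$ with $n_1$ large.

By Lemma 7(b), either $|\chi|>n$ or $\chi=1+O(n^{-2})$. Hence $|\chi|\ge1/2$, and
$$\mu:=m+15(1-\chi)\quad\text{satisfies}\quad|\mu|\ge m-1.$$
The orbit is not reset, and $|\omega|$ is at least a constant times $n^7|P|^m$. It follows that $|P|^m=O(n^{-3})$ and $|\omega|\le2n^4$. So $y_n$ is near a root $\beta$. Likewise $Y=y_{n+1}$ is near a root $\beta'$.

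Let $\partial=P\,d/dP$. Then $\partial\omega=\mu\omega$. Both $N-\beta$ and $\partial N$ are $O(n^{-7}|\omega|)$, so $z_n-N\sim z_n-\beta$. Using (7), we obtain, uniformly as $n\to\infty$,
$$\partial Y=\frac{\omega}{(1+\omega)^2}\Big(\mu(z_n-N)+O(n^{-3})\Big)\sim\mu\frac{Y-\beta}{1+\omega}\sim\mu\frac{(Y-\beta)(Y-z_n)}{\beta-z_n}.\tag{10}$$

In our metric, the derivative of $y_n\mapsto y_{n+1}$ has norm $\kappa_n\sim|\partial Y|/|Y-\beta'|$. Since $|Y-\beta|\ge|Y-\beta'|$ and $|\omega|\le2n^4$, we get
$$\kappa_n\ge n^{-4}.\tag{11}$$

Suppose in addition that $|P_{n+1}|>1/(n+1)$. Then $|Y-z_n|\sim|Y-\alpha|$. So both $|Y-\beta|$ and $|Y-z_n|$ are at least $(1-o(1))|Y-\beta'|$. The larger of the two is at least $|\beta-z_n|/2$. The last expression in (10) therefore gives
$$\kappa_n\ge m/4.\tag{12}$$

Each map $y_n\mapsto y_{n+1}$ has degree at most $d(m+15)\le2dm$. By (11) and the change of variables formula, the positions at time $n_1$ of unabsorbed orbits that are thrown at time $n$ have area at most
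$$(2dm)^n(n!)^8\operatorname{area}(\Theta_n).$$
This is summable, by (6) and (8). So almost every unabsorbed orbit is thrown only finitely often. By Lemma 7(a), such an orbit satisfies $|P_n|>1/n$ for all $n$ from some time $n_2\ge n_1$ on.

Fix $n_2$. The region $\{1/n<|P|<1\}$ has area $2\pi d\log n$. By (12), the positions at time $n_2$ of these orbits have area at most
$$\Big(\frac{2dm}{(m/4)^2}\Big)^{n-n_2}2\pi d\log n\ \le\ 2^{-(n-n_2)}\,2\pi d\log n$$
for every $n>n_2$. They therefore form a null set. Pulling back to time $0$ and taking the union over $n_2$ proves Theorem C. ∎

## 5. Two remaining questions

1. For $d\ge4$, the least number of variables of a generally convergent method with superattracting solutions lies between 2 and 5. What is it?
2. The method of Theorem B treats its coordinates in order, as the Gauss–Seidel variants of the classical methods do. Can it be chosen to commute with permutations of the coordinates?
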